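\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{ques}{Question}

\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ric}{\mathrm{Ric}}

\title{On the Failure of Rigidity for K\"ahler-Einstein Surfaces\\
of Negative Bisectional Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $X$ be a compact complex manifold with ample canonical line bundle. By
Aubin \cite{Au} and Yau \cite{Y1}, $X$ carries a K\"ahler-Einstein metric,
unique up to scale. The metric is not explicit, and the sign of its
holomorphic bisectional curvature is known in very few cases. Siu-Yang
\cite{SY} studied compact K\"ahler-Einstein surfaces of nonpositive
bisectional curvature. They characterized quotients of the ball by a pointwise
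pinching condition, and conjectured that negativity of the curvature should
suffice (see Guan \cite{Gu} for the history and for improved pinching
constants). This was disproved by Guenancia-Hamenst\"adt \cite{GH}, who showed
that the K\"ahler-Einstein metric has negative sectional curvature on certain
branched covers of ball quotients.

To our knowledge, ball quotients and the manifolds of \cite{GH} are the only
compact K\"ahler-Einstein manifolds of dimension $\geq 2$ known to have
negative bisectional curvature. All of them have negative sectional curvature.
They are even strongly negatively curved, hence strongly rigid by Siu
\cite{Siu}. This leaves open the weaker form of the problem of Siu-Yang:
\emph{is a compact K\"ahler-Einstein surface of negative bisectional curvature
necessarily rigid, and must it at least carry some metric of nonpositive
sectional curvature?}

The Einstein condition is the point of the question. Kodaira fibrations with
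nowhere vanishing Kodaira-Spencer map carry K\"ahler metrics of negative
bisectional curvature by To-Yeung \cite{TY}, following the Hermitian
construction of Tsai \cite{Ts}, and so do the complete intersections of Mohsen
\cite{Mo}. Those metrics are induced from the Weil-Petersson and Fubini-Study
metrics respectively, and they do not determine the sign of the curvature of
the K\"ahler-Einstein metric.

In this article we answer both parts of the question in the negative. We show
that the K\"ahler-Einstein metric has negative bisectional curvature on a
class of Kodaira fibrations. The class contains surfaces with arbitrarily many
moduli which admit no Riemannian metric of nonpositive sectional curvature,
and its Chern slopes $c_1^2/c_2$ fill the rational points of an interval with
left endpoint $2$. In this connection, LeBrun \cite{Le} has asked whether the
K\"ahler-Einstein metric of a surface has negative sectional curvature exactly
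when the surface is close to the Miyaoka-Yau line $c_1^2=3c_2$. We do not
settle that question, but its analogue for bisectional curvature has a
negative answer.

Our surfaces are branched covers of quotients of the bidisk. The plan of
comparing the Einstein metric with a model of cohomogeneity one on a wide
collar of the branch locus is that of Fine-Premoselli \cite{FP} and of
\cite{GH}, and goes back to Gromov-Thurston \cite{GT}. For the ball the model
was first studied by Bland \cite{Bl}. In those works the symmetric space has
rank one, so that away from the branch locus it suffices to know that the
metric is close to the symmetric one. On the bidisk the bisectional curvature
has zeros at every point, and no estimate of closeness can decide the sign.
What is new here is a maximum principle which decides it, together with the
curvature of the model in rank two.

\section{K\"ahler-Einstein metrics on Kodaira fibrations}

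\subsection{Statement of main results}

For a K\"ahler form $\omega=\sqrt{-1}\sum g_{i\bar j}\,dz_i\wedge d\bar z_j$
we put
\begin{equation}\label{curv}
R_{i\bar jk\bar l}=-\partial_k\partial_{\bar l}\,g_{i\bar j}
+\sum g^{p\bar q}\,\partial_kg_{i\bar q}\,\partial_{\bar l}\,g_{p\bar j}.
\end{equation}
The bisectional curvature is negative if $R(U,\bar U,V,\bar V)<0$ for all
nonzero vectors $U,V$ of type $(1,0)$. K\"ahler-Einstein metrics are
normalized by $\Ric(\omega)=-2\omega$. The unit disk $\Delta$ carries the
metric $2|dz|^2/(1-|z|^2)^2$, and $\Delta^2$ the product metric, with K\"ahler
form
$$
\omega_0=-\ddb\log\big((1-|z|^2)(1-|w|^2)\big).
$$
A Kodaira fibration is a compact complex surface with a holomorphic submersion
onto a curve, with connected fibers, which is not locally trivial. We say that
$X$ has \emph{at least $d$ moduli} if it belongs to a holomorphic family over
a $d$-dimensional ball in which each isomorphism class occurs at most
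countably often.

\begin{theo}\label{main}
There exist arbitrarily large integers $h$ with the following property. For
every rational number $q$ with $2<q\leq 2+\frac{3}{8h-6}$ there is a Kodaira
fibration $X$ with $c_1^2(X)/c_2(X)=q$ such that
\begin{enumerate}
\item[\rm(a)] the K\"ahler-Einstein metric of $X$ has negative holomorphic
bisectional curvature;
\item[\rm(b)] $X$ has at least $3h-3$ moduli;
\item[\rm(c)] if $q=2+\frac{3}{8h-6}$, then $X$ admits no smooth Riemannian
metric of nonpositive sectional curvature.
\end{enumerate}
\end{theo}

Theorem \ref{main} comes from a general statement on branched covers. By a
\emph{diagonal disk} in $\Delta^2$ we mean the graph of an automorphism of
$\Delta$. Let $Y=\Delta^2/\Gamma$, where
$\Gamma\subset\Aut(\Delta)\times\Aut(\Delta)$ is a torsion-free cocompact
lattice. A nonempty curve $D\subset Y$ will be called
\emph{$\rho$-separated} if its preimage in $\Delta^2$ is a union of diagonal
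disks at mutual distance at least $\rho$.

\begin{theo}\label{cover}
For every integer $k\geq2$ there is a number $\rho(k)$ with the following
property. Let $Y$ be as above and let $D\subset Y$ be $\rho(k)$-separated. Let
$\pi:X\to Y$ be a finite holomorphic map from a smooth connected compact
surface, unramified over $Y-D$, whose ramification index along each component
of $\pi^{-1}(D)$ lies between $2$ and $k$. Then $K_X$ is ample, and the
K\"ahler-Einstein metric of $X$ has negative holomorphic bisectional
curvature.
\end{theo}

\subsection{Reduction to branched covers}

We first deduce Theorem \ref{main} from Theorem \ref{cover}. The surfaces are
given by the classical construction of Kodaira \cite{Ko} and Atiyah \cite{At}.
For (c) we use the theorem of Stadler \cite[Theorem 1]{St}, which solves an
exercise of Gromov: \emph{if $\Sigma$ is a closed hyperbolic surface, a closed
$4$-manifold which is a nontrivial finite branched covering of
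$\Sigma\times\Sigma$ with branch locus the diagonal admits no smooth
Riemannian metric of nonpositive sectional curvature.}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Sigma=\Delta/\Lambda$ be a compact Riemann surface all of whose closed
geodesics are longer than $\sqrt2\,\rho(2)$, and let $h$ be its genus. Since
surface groups are residually finite, every compact Riemann surface of genus
$\geq2$ has such finite unramified covers, with $h$ as large as we please.

Fix integers $n,N$ with $2\leq 2n\leq N$. Let $T\to\Sigma$ be a connected
unramified cyclic cover of degree $N$, with deck group generated by $\sigma$.
Let $\nu:S\to T$ be the cover defined by
$\pi_1(T)\to H_1(T,\mathbb Z/2)$. Put $Y=S\times T$, and let $D\subset Y$ be
the union of the graphs of $\sigma^i\circ\nu$, $0\leq i<2n$. These graphs are
disjoint, and they lift to graphs of elements of $\Lambda$. For
$\gamma\neq\gamma'$ in $\Lambda$, the distance from $(z,\gamma z)$ to the
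graph of $\gamma'$ is $d_\Delta(\gamma z,\gamma'z)/\sqrt2$. Hence $D$ is
$\rho(2)$-separated.

The class of $D$ is divisible by $2$ in $H^2(Y,\mathbb Z)$. Indeed, its
K\"unneth components are given by the even integers $2n$ and $2n\deg\nu$, and
by the homomorphism
$\sum_i\nu^*(\sigma^i)^*:H^1(T,\mathbb Z)\to H^1(S,\mathbb Z)$, which vanishes
modulo $2$ by the choice of $\nu$. By the Lefschetz theorem on
$(1,1)$-classes and the divisibility of $\mathrm{Pic}^0(Y)$, the line bundle
$\mathcal O(D)$ has a square root. Let $\pi:X\to Y$ be the resulting double
cover, branched exactly along $D$. Theorem \ref{cover} gives (a).

Write $e_S=2g(S)-2$ and $e_T=2g(T)-2=N(2h-2)$. Each component of $D$ has
self-intersection $-e_S$, Euler characteristic $-e_S$ and degree $2e_S$ with
respect to $K_Y$. Thus
$$
c_1^2(X)=2\big(K_Y+\tfrac12D\big)^2=4e_Se_T+7ne_S,\qquad
c_2(X)=2e_Se_T+2ne_S,
$$
and, with $\lambda=n/N$,
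$$
\frac{c_1^2(X)}{c_2(X)}=2+\frac{3\lambda}{4h-4+2\lambda}.
$$
As $\lambda$ runs through the rational numbers in $(0,\frac12]$, this runs
through the rational numbers in $(2,2+\frac3{8h-6}]$. The map $X\to S$ is a
submersion with connected fibers, because $D$ is a disjoint union of sections.
It is not locally trivial, because $c_1^2(X)\neq2c_2(X)$.

Let now $\Sigma_t$ vary over a small ball around $\Sigma$ in Teichm\"uller
space, which has dimension $3h-3$. The pairs $(Y_t,D_t)$ form a holomorphic
family which is differentiably trivial, so the double cover extends to a
holomorphic family $X_t$. Each $X_t$ maps onto $\Sigma_t$, and so does any
smooth ample curve on $X_t$. By the theorem of de Franchis-Severi, a given
curve maps onto only finitely many curves of genus $\geq2$ up to isomorphism.
Therefore a given surface is isomorphic to $X_t$ for at most countably many
$t$, which is (b).

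Finally, if $\lambda=\frac12$, then $D$ is the full preimage of the diagonal
under the unramified cover $Y\to\Sigma\times\Sigma$. Stadler's theorem gives
(c).
\end{proof}

The proof of Theorem \ref{cover} runs as follows. Off the ramification curve
the K\"ahler-Einstein metric is $\omega_0+\ddb\varphi$, where $\varphi$ is
positive, and is small far from the curve. Where $\varphi$ is small, the
bisectional curvature of the two factor directions is $-L_1L_2\varphi$ to
first order, $L_1$ and $L_2$ being the Laplacians of the two factors. On the
cyclic cover of $\Delta^2$ branched along a single diagonal disk, symmetry
forces $L_1\varphi=L_2\varphi$, and the Einstein equation then gives
$L_1L_2\varphi=\varphi+O(\varphi^2)$. On $X$ there is no such symmetry.
However, the inequality $L_1L_2\varphi\geq\varphi/2$ is inherited from the
model on the boundary of a wide tube, and a maximum principle carries it to
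the whole exterior. Inside the tube we need the curvature of the model itself,
which is governed by an ordinary differential equation.

\section{Cyclic covers of the bidisk}

\subsection{Basic facts and notations}

\subsubsection{The models}

Let $r$ be the distance to the diagonal in $\Delta^2$, and put
$$
u=\log\frac{|z-w|^2}{(1-|z|^2)(1-|w|^2)}=\log\sinh^2r .
$$
Off the diagonal we have $\ddb u=\omega_0$ and
$|\partial u|^2_{\omega_0}=2(1+e^{-u})$. For a function $F$ of one variable it
follows that
\begin{equation}\label{ansatz}
\begin{aligned}
\ddb F(u)&=F'\omega_0+F''\sqrt{-1}\,\partial u\wedge\bar\partial u,\\
\big(\ddb F(u)\big)^2&=F'\big(F'+2(1+e^{-u})F''\big)\,\omega_0^2 .
\end{aligned}
\end{equation}
For $j\geq2$ consider the smooth surface
$$
\Omega_j=\{(z,w,\zeta)\in\Delta^2\times\mathbb C:\ \zeta^j=z-w\},
$$
with its projection $\pi_j$ to $\Delta^2$. We keep the notations $r$, $u$,
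$\omega_0$ for the pull-backs. For $\gamma\in\Aut(\Delta)$ the function
$(\gamma z-\gamma w)/(z-w)$ has no zero on $\Delta^2$, hence has a $j$-th
root, so that $(\gamma,\gamma)$ lifts to $\Omega_j$. The group $\mathcal G_j$
of all such lifts is transitive on each level set of $r$. It acts cocompactly
on each set $\{r\leq r_0\}$.

Choose a smooth convex function $F_j$ on $\mathbb R$ such that
$$
F_j(u)=u\quad\text{for }u\geq0,\qquad
F_j'(u)=\frac{j+1}{2j}+e^{u/j}\quad\text{for }u\ll0,
$$
and put
$$
\theta=\ddb F_j(u),\qquad f=2\big(F_j(u)-u\big)-\log(\theta^2/\omega_0^2).
$$
The function $t=e^{u/j}$ is $|\zeta|^2$ times a smooth positive function. Near
$\{r=0\}$ we have $\theta=\frac{j+1}{2j}\omega_0+j\ddb t$, so $\theta$ extends
to a K\"ahler form on $\Omega_j$. It is complete, since
$\theta\geq\frac12\omega_0$ and $\pi_j$ is proper. By \eqref{ansatz}, both
$e^{2(F_j-u)}$ and $\theta^2/\omega_0^2$ are $t^{1-j}$ times a smooth positive
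function of $t$ near $t=0$. Hence $f$ is smooth on $\Omega_j$. Both $\theta$
and $f$ are $\mathcal G_j$-invariant, and on $\{r\geq1\}$ we have
$\theta=\omega_0$ and $f=0$.

\subsubsection{Standard charts on a branched cover}

Fix $k$. Let $\pi:X\to Y$ be as in Theorem \ref{cover}, with $D$
$\rho$-separated for some $\rho\geq10$. On $X$ we write $\omega_0$ for the
pull-back of the metric of $Y$, and $r(p)$ for the distance from $\pi(p)$ to
$D$.

In $\Delta^2$, the open tubes of radius $\rho/2$ about the disks lying over
$D$ are disjoint. The complement of the central disk in such a tube has
fundamental group $\mathbb Z$. Hence each component of the part of
$X\times_Y\Delta^2$ lying over a tube is isomorphic to
$\{r<\rho/2\}\subset\Omega_j$ for some $j$, $2\leq j\leq k$, by an isomorphism
covering an element of $\Aut(\Delta)\times\Aut(\Delta)$. We obtain locally
biholomorphic maps
$$
\iota:\ \Omega_j\cap\{r<\rho/2\}\longrightarrow X,
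$$
which we call \emph{standard charts}. They preserve $r$ and $\omega_0$, and
their images cover $\{r<\rho/2\}\subset X$. The composite of a standard chart
with an element of $\mathcal G_j$ is again one. Thus $\theta$, $f$ and
$F_j(u)-u$ descend to this part of $X$. We extend them by $\omega_0$, $0$ and
$0$ respectively.

\subsubsection{The Monge-Amp\`ere equation}

We use the theorem of Aubin and Yau with its a priori estimates, in the form
given by Cheng-Yau \cite[\S4]{CY}.

\begin{prop}[\cite{Au}, \cite{Y1}, \cite{CY}]\label{CY}
Let $(M,\theta)$ be a complete K\"ahler surface and $f$ a smooth real function
on $M$. Suppose that there are positive constants $b,b_0,b_1,\dots$ such that
each point of $M$ is the image of $0$ under a locally biholomorphic map from
the unit ball of $\mathbb C^2$, under which $\theta$ pulls back to at least
$b$ times the Euclidean form, and the pull-backs of $\theta$ and $f$ have
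$C^l$-norms at most $b_l$ for all $l$. Then the equation
\begin{equation}\label{MA}
(\theta+\ddb\psi)^2=e^{2\psi+f}\theta^2
\end{equation}
has a unique solution $\psi$ which is bounded together with each of its
derivatives and for which $\theta+\ddb\psi$ is uniformly equivalent to
$\theta$. These bounds and the constant of equivalence depend only on $b$ and
the $b_l$.
\end{prop}

From now on $M$ denotes either $X$ or one of $\Omega_2,\dots,\Omega_k$. The
hypothesis of Proposition \ref{CY} holds on $M$ with constants depending only
on $k$. On $\{r\leq2\}$ this follows from the cocompactness of the actions of
the $\mathcal G_j$, and on $\{r>2\}$ from the homogeneity of $\Delta^2$. Put
$$
\omega=\theta+\ddb\psi,\qquad \varphi=\psi+F_j(u)-u .
$$
On $\{r>0\}$, equation \eqref{MA} becomes
\begin{equation}\label{KE}
\omega=\omega_0+\ddb\varphi,\qquad \omega^2=e^{2\varphi}\omega_0^2 .
\end{equation}
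Hence $\Ric(\omega)=-2\omega$, and $\omega$ is the complete K\"ahler-Einstein
metric of $M$. In particular $K_X$ is ample. We have $\varphi=\psi$ on
$\{r\geq1\}$, and $\varphi\to+\infty$ as $r\to0$. For $M=\Omega_j$ we write
$\psi_j$ for $\psi$. By uniqueness it is $\mathcal G_j$-invariant, so that on
$\Omega_j$ both $\psi_j$ and $\varphi$ are functions of $u$.

\begin{lem}\label{decay}
\begin{enumerate}
\item[\rm(a)] $\varphi>0$ on $\{r>0\}$.
\item[\rm(b)] For every $\varepsilon>0$ there is $r_\varepsilon$, independent
of $M$, such that $\varphi\leq\varepsilon$ on $\{r\geq r_\varepsilon\}$.
\item[\rm(c)] There are constants $C_l$, depending only on $k$ and $l$, such
that $|\nabla^l\varphi|\leq C_l\,\varphi$ on $\{r\geq2\}$, the derivatives and
norms being those of $\omega_0$.
\end{enumerate}
\end{lem}

\begin{proof}
The Schwarz lemma for volume forms (\cite{Y2}, \cite{MY}) says that a
holomorphic map between complete K\"ahler-Einstein manifolds of the same
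dimension and the same negative Einstein constant does not increase volume
forms. Applied to $\pi$ or $\pi_j$, it gives $\varphi\geq0$. Let
$(a^{i\bar j})$ be the mean over $0\leq\tau\leq1$ of the inverse matrices of
the metrics $(1-\tau)\omega_0+\tau\omega$. Taking logarithms in \eqref{KE} we
obtain the linear elliptic equation
$$
\sum a^{i\bar j}\varphi_{i\bar j}=2\varphi .
$$
As $\{r>0\}$ is connected and $\varphi\not\equiv0$, the strong maximum
principle gives (a). On $\{r\geq1\}$, Proposition \ref{CY} bounds the
ellipticity constant and all derivatives of the coefficients in terms of $k$.
Harnack's inequality and the interior Schauder estimates, applied on unit
balls of $\Delta^2$, give (c).

For (b), let $p\in M$ and move a lift of its image to the origin of
$\Delta^2$. The ball of radius $r(p)$ about the origin misses the branch
locus, so we may regard $\varphi$ as a solution of \eqref{KE} on that ball.
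Suppose that the ball contains the closure of $(\tau\Delta)^2$, where
$\tau<1$. Let $\omega_\tau$ be the complete K\"ahler-Einstein metric of
$(\tau\Delta)^2$, and write $\omega_\tau^2=e^{2\varphi_\tau}\omega_0^2$. Then
$\omega_\tau=\omega_0+\ddb\varphi_\tau$, and $\varphi_\tau\to+\infty$ at the
boundary. At a maximum point of $\varphi-\varphi_\tau$ we have
$\omega\leq\omega_\tau$, hence $\varphi\leq\varphi_\tau$. It follows that
$\varphi(p)\leq\varphi_\tau(0)=-2\log\tau$, and we may let $\tau\to1$ as
$r(p)\to\infty$.
\end{proof}

\subsection{The curvature of the models}

\begin{theo}\label{model}
For every $j\geq2$, the complete K\"ahler-Einstein metric of $\Omega_j$ has
negative holomorphic bisectional curvature.
\end{theo}

We shall use the following remark twice. Given a basis $(e_1,e_2)$ of the
tangent space and vectors $U=U_1e_1+U_2e_2$, $V=V_1e_1+V_2e_2$, put
\begin{equation}\label{mono}
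a_1=U_1V_1,\qquad a_2=U_2V_2,\qquad a_3=U_1V_2+U_2V_1 .
\end{equation}
By the K\"ahler symmetries, $R(U,\bar U,V,\bar V)$ is a Hermitian form in
$(a_1,a_2,a_3)$, with diagonal coefficients $R_{1\bar11\bar1}$,
$R_{2\bar22\bar2}$, $R_{1\bar12\bar2}$. The $a_i$ are the coefficients of a
product of two linear forms, so they do not all vanish when $U,V\neq0$.

\subsection{Proof of Theorem \ref{model}}

\subsubsection{The Einstein equation}

On $\{r>0\}$ we have $\omega=\ddb F(u)$ with $F=u+\varphi$. A prime will
denote $d/du$. Put
$$
x=F',\qquad y=1-x=-\varphi',\qquad c=\cosh r,\qquad
\mu=\frac{c^2-1}{2c^2}.
$$
From $c^2=1+e^u$ we get $c'=c\mu$ and $\mu'=\mu(1-2\mu)$.

Use the coordinates $z=\xi+\eta$, $w=\xi-\eta$. Every $\mathcal G_j$-orbit
meets $\{\xi=0\}$, so it suffices to compute there. With $s=|\eta|^2$ we have
\begin{equation}\label{exp}
u=\log\frac{4s}{(1-s)^2}
+\frac{2|\xi|^2+\bar\eta^2\xi^2+\eta^2\bar\xi^2}{(1-s)^2}+O(|\xi|^4).
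\end{equation}
Along $\{\xi=0\}$ we have $c=(1+s)/(1-s)$, and for any function $\chi(u)$
\begin{equation}\label{rad}
\eta\,\partial_\eta\chi=\bar\eta\,\partial_{\bar\eta}\chi=c\chi',\qquad
s\,\partial_\eta\partial_{\bar\eta}\chi=c^2(\chi''+\mu\chi').
\end{equation}
The metric is diagonal there. Its coefficient $g_{\xi\bar\xi}$ equals
$2x/(1-s)^2$, so that $x>0$. Put $\beta=x'/x$. Then
\begin{equation}\label{P}
P_1:=g_{\eta\bar\eta}=\frac{c^2x(\beta+\mu)}{s},\qquad
P_2:=g_{\xi\bar\xi}=\frac{c^2x\mu}{s}=\frac{xe^u}{2s}=\frac{x(c+1)^2}{2}.
\end{equation}
In particular $\beta+\mu>0$, and we may define
$$
\alpha=\frac{\beta}{\beta+\mu},\qquad\text{so that}\qquad
\frac{P_2}{P_1}=1-\alpha,\qquad \alpha\mu=(1-\alpha)\beta .
$$
For $\omega_0$ both coefficients equal $2/(1-s)^2$. The second equation in
\eqref{KE} therefore reads
\begin{equation}\label{ode}
1-\alpha=x^2e^{-2\varphi}.
\end{equation}
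Differentiating \eqref{ode} and the identity $\beta=\mu\alpha/(1-\alpha)$, we
find
\begin{equation}\label{sys}
\begin{gathered}
y'=-(1-y)\beta,\qquad \alpha'=-2(1-\alpha)(y+\beta),\\
\frac{\beta'}{\beta+\mu}=\alpha-2(1-\alpha)\beta-2(y+\beta).
\end{gathered}
\end{equation}

\begin{lem}\label{signs}
We have $y>0$, $\beta>0$ and $0<\alpha<1$ for all $u$. Moreover
$(x,\beta,\alpha)\to(1,0,0)$ as $u\to+\infty$, and
$(x,\beta,\alpha)\to(\frac{j+1}{2j},0,1)$ as $u\to-\infty$.
\end{lem}

\begin{proof}
By Lemma \ref{decay}, the functions $\varphi,\varphi',\varphi''$ tend to $0$
as $u\to+\infty$, which gives the first limit. On the curve $\{\xi=0\}$ the
function $\psi_j$ is smooth in $\zeta$, where $\zeta^j=2\eta$, and
$d/du=(jc)^{-1}\zeta\partial_\zeta$ on functions of $u$. Hence $\psi_j'$ and
$\psi_j''$ tend to $0$ as $u\to-\infty$. Since $F=F_j+\psi_j$, we get
$x\to\frac{j+1}{2j}$ and $\beta\to0$. Since $\varphi\to+\infty$, \eqref{ode}
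gives $\alpha\to1$.

At a point where $x\leq1$, equation \eqref{ode} and $\varphi>0$ give
$0<\alpha<1$, and hence $\varphi''=x\beta>0$. In particular $\varphi''>0$ at
every zero of $\varphi'$. If we had $\varphi'(u_1)\geq0$ for some $u_1$, it
would follow that $\varphi'>0$ on $(u_1,\infty)$. This is impossible, as
$\varphi$ is positive and tends to $0$. So $x<1$ everywhere, and the
inequalities follow.
\end{proof}

\subsubsection{The curvature tensor}

Take the unitary basis $e_1=P_1^{-1/2}\partial_\eta$,
$e_2=P_2^{-1/2}\partial_\xi$ along $\{\xi=0\}$.

\begin{lem}\label{tensor}
In the notations of \eqref{mono},
\begin{equation}\label{form}
-R(U,\bar U,V,\bar V)=A\big(|a_1|^2+|a_2|^2\big)
+2E\,\mathrm{Re}(a_1\bar a_2)+B|a_3|^2,
\end{equation}
where
\begin{gather*}
xA=1+(3-\alpha)\beta,\qquad xB=1-2y-(3-\alpha)\beta,\\
xE=(1-\alpha)(1+2y+3\beta).
\end{gather*}
\end{lem}

\begin{proof}
The potential $F(u)$ is even in $\xi$, so the components of $R$ with an odd
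number of indices $2,\bar2$ vanish. Put $B=-R_{1\bar12\bar2}$ and
$E=-R_{2\bar12\bar1}$. The Einstein condition gives
$-R_{1\bar11\bar1}=-R_{2\bar22\bar2}=2-B$, which we call $A$. It remains to
compute $B$ and $E$.

By \eqref{curv}, $B=P_1^{-1}\partial_\eta\partial_{\bar\eta}\log P_2$. By
\eqref{P}, $\log P_2$ differs from $\log x+u$ by a harmonic function of
$\eta$. Hence \eqref{rad} gives
\begin{equation}\label{B}
xB=\frac{\beta'+\mu(1+\beta)}{\beta+\mu}.
\end{equation}
Substituting \eqref{sys} and $\mu/(\beta+\mu)=1-\alpha$, we obtain the formula
for $xB$, and with it the formula for $xA=2x-xB$.

By \eqref{exp}, $\partial_\xi^2F(u)=P_2\bar\eta^2$ along $\{\xi=0\}$. Hence
\eqref{curv} gives
$$
E=-\frac{R_{\xi\bar\eta\xi\bar\eta}}{P_1P_2}
=\frac1{P_2}\,\partial_{\bar\eta}
\Big(\frac1{P_1}\,\partial_{\bar\eta}(P_2\bar\eta^2)\Big).
$$
Since $\bar\eta\,\partial_{\bar\eta}\log P_2=c(1+\beta)-1$, the expression in
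the large parentheses is $\bar\eta Z$, where
$$
Z=(1-\alpha)(1+c+c\beta)=1+c-\alpha\,\frac{(c+1)^2}{2c}.
$$
Here we used $(1-\alpha)\beta=\alpha\mu$. Using $cc'=(c^2-1)/2$, we find
$$
\partial_{\bar\eta}(\bar\eta Z)=Z+cZ'
=\frac{(c+1)^2}{2}\big(1-\alpha+\alpha\mu-\alpha'\big).
$$
Thus $E$ is real, and by \eqref{P} and \eqref{sys},
$$
xE=1-\alpha+\alpha\mu-\alpha'=(1-\alpha)(1+2y+3\beta).\qedhere
$$
\end{proof}

\subsubsection{Conclusion of the proof}

By Lemma \ref{signs} we have $E>0$. The form \eqref{form} is therefore
positive definite as soon as the two functions
\begin{align*}
G&=x(A-E)=\alpha(1+2y+2\beta)-2y,\\
H&=xB=1-2y-(3-\alpha)\beta
\end{align*}
are positive. The sign of $G$ will come from infinity, and the sign of $H$
from the ramification curve.

We have $G'=-2(1-\alpha)y'+(1+2y+2\beta)\alpha'+2\alpha\beta'$. By \eqref{sys}
and $\alpha(\beta+\mu)=\beta$, this equals
$$
-2y-4y^2-14y\beta-12\beta^2+\alpha\big(2y+2\beta+4y^2+10y\beta+8\beta^2\big),
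$$
that is,
$$
G'=2(y+\beta)\,G-2y-(10-2\alpha)y\beta-(12-4\alpha)\beta^2 .
$$
By Lemma \ref{signs}, $G'<0$ wherever $G\leq0$. If $G(u_1)\leq0$ for some
$u_1$, then $G$ is negative and decreasing on $(u_1,\infty)$. This contradicts
$G\to0$ as $u\to+\infty$. Hence $G>0$ everywhere.

Next, $H'=2x\beta-(3-\alpha)\beta'+\beta\alpha'$. By \eqref{B} we have
$\beta'=(\beta+\mu)H-\mu(1+\beta)$, and by \eqref{sys} we have
$\alpha'=G-\alpha-2\beta$. Substituting, and using
$\alpha\mu=(1-\alpha)\beta$ once more, we obtain
$$
H'=-(\beta+3\mu)\,H+3\mu(1+\beta)+\beta G .
$$
Thus $H'>0$ at any zero of $H$. Since $H\to1/j$ as $u\to-\infty$, there can be
no first zero, and $H>0$ everywhere.

This proves Theorem \ref{model} on $\{r>0\}$. As $r\to0$ we have
$$
A\to\frac{2j}{j+1},\qquad B\to\frac2{j+1},\qquad E\to0 .
$$
So the bisectional curvature stays below a negative constant near $\{r=0\}$,
and by continuity it is negative on $\{r=0\}$ as well. \qed

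\section{From the models to compact surfaces}

\subsection{Convergence near the ramification curve}

\begin{lem}\label{conv}
Let $r_0,\delta>0$. If $\rho$ is sufficiently large in terms of $k$, $r_0$ and
$\delta$, then for every standard chart $\iota$ the $C^4$-norm of
$\iota^*\psi-\psi_j$ on $\{r\leq r_0\}$, measured with $\theta$, is at most
$\delta$.
\end{lem}

\begin{proof}
Suppose not. Then there are covers $X_m$ with $\rho_m\to\infty$, standard
charts $\iota_m$ and points $p_m\in\{r\leq r_0\}$ at which the estimate fails.
We may assume that $j$ is independent of $m$. Composing $\iota_m$ with an
element of $\mathcal G_j$, we may also assume that the $p_m$ stay in a compact
set. By the uniform bounds of Proposition \ref{CY}, a subsequence of the
functions $\iota_m^*\psi$ converges smoothly on compact subsets of $\Omega_j$.
The limit solves \eqref{MA} and satisfies the same bounds. By uniqueness it is
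$\psi_j$, a contradiction.
\end{proof}

\subsection{A maximum principle away from the ramification curve}

The commuting operators
$$
L_1=(1-|z|^2)^2\partial_z\partial_{\bar z},\qquad
L_2=(1-|w|^2)^2\partial_w\partial_{\bar w},\qquad L=L_1+L_2
$$
are invariant under $\Aut(\Delta)\times\Aut(\Delta)$. They are thus defined on
$\{r>0\}\subset M$ and are compatible with standard charts. In this subsection
we work on $\{r\geq2\}$, where $\varphi$ is bounded in terms of $k$. The
letter $C$, and the constants implied by $O(\cdot)$, depend only on $k$.

\begin{lem}\label{super}
There is a constant $K>0$, depending only on $k$, such that the function
$$
W=L_1L_2\varphi-\tfrac12\varphi-K\varphi^2
$$
satisfies $(L-2)W\leq0$ on $\{r\geq2\}$. If $M=\Omega_j$, then moreover
$W\geq\frac12\varphi-C\varphi^2$ on $\{r\geq2\}$.
\end{lem}

\begin{proof}
Expanding \eqref{KE}, we get
$$
(L-2)\varphi=Q,\qquad\text{where}\quad
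Q=e^{2\varphi}-1-2\varphi-\frac{(\ddb\varphi)^2}{\omega_0^2}.
$$
By Lemma \ref{decay}(c), $Q$ and its derivatives up to order $4$ are
$O(\varphi^2)$. We can therefore choose $K$ so that
$$
(L-2)\big(L_1L_2\varphi-\tfrac12\varphi\big)=L_1L_2Q-\tfrac12Q
\leq2K\varphi^2 .
$$
Let $\lambda_1,\lambda_2$ be the eigenvalues of $\ddb\varphi$ with respect to
$\omega_0$. Then
$2\varphi=\sum\log(1+\lambda_i)\leq\sum\lambda_i=L\varphi$. As $\varphi>0$, it
follows that
$$
(L-2)\varphi^2=2\varphi L\varphi+2|\partial\varphi|^2-2\varphi^2
\geq2\varphi^2 .
$$
The two inequalities give $(L-2)W\leq0$.

On $\Omega_j$, the function $\varphi$ is the pull-back of a function of $u$ on
$\Delta^2$. Then $L_1\varphi$ and $L_2\varphi$ are invariant under the
diagonal action of $\Aut(\Delta)$, so they too are functions of $u$. The
exchange of $z$ and $w$ interchanges them and preserves $u$, so they are
equal. Thus $L_1\varphi=L_2\varphi=\varphi+\frac12Q$, and
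$$
L_1L_2\varphi=\varphi+\tfrac12Q+\tfrac12L_1Q=\varphi+O(\varphi^2).\qedhere
$$
\end{proof}

\begin{lem}\label{far}
There is $\varepsilon_0>0$, depending only on $k$, such that $\omega$ has
negative bisectional curvature at every point where $r\geq2$,
$\varphi\leq\varepsilon_0$ and $W\geq0$.
\end{lem}

\begin{proof}
Use the coordinates $(z,w)$ of $\Delta^2$, centered at the point, and the
basis $e_1=\partial_z$, $e_2=\partial_w$. The first derivatives of the
coefficients of $\omega_0$ vanish at the origin. If $R^0$ denotes the
curvature of $\omega_0$, then \eqref{curv} and Lemma \ref{decay}(c) give
$$
R_{i\bar jk\bar l}=R^0_{i\bar jk\bar l}-\varphi_{i\bar jk\bar l}+O(\varphi^2)
=R^0_{i\bar jk\bar l}+O(\varphi).
$$
The only nonzero components of $R^0$ are
$R^0_{1\bar11\bar1}=R^0_{2\bar22\bar2}=-2$. Since $W\geq0$,
$$
-R_{1\bar12\bar2}=L_1L_2\varphi+O(\varphi^2)\geq\tfrac12\varphi-C\varphi^2 .
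$$
In the notations of \eqref{mono}, and with $|a|^2=|a_1|^2+|a_2|^2$, we
conclude that
\begin{align*}
-R(U,\bar U,V,\bar V)
&\geq(2-C\varphi)|a|^2-2C\varphi\,|a|\,|a_3|
+\big(\tfrac12\varphi-C\varphi^2\big)|a_3|^2\\
&\geq(1-C\varphi)|a|^2+\big(\tfrac12\varphi-(C+C^2)\varphi^2\big)|a_3|^2 .
\end{align*}
Both coefficients are positive when $\varphi$ is positive and sufficiently
small.
\end{proof}

\subsection{Proof of Theorem \ref{cover}}

By Lemma \ref{decay} and the last assertion of Lemma \ref{super}, we can
choose $r_0\geq2$, depending only on $k$, such that $\varphi\leq\varepsilon_0$
on $\{r\geq r_0\}$ for every $M$, and such that $W>0$ on the level set
$\{r=r_0\}$ of each of $\Omega_2,\dots,\Omega_k$. On that level set $W$ is
constant. By Theorem \ref{model} and cocompactness, the bisectional curvature
of each of these models is bounded above by a negative constant on
$\{r\leq r_0\}$.

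Both the curvature and $W$ depend continuously on the $4$-jet of $\psi$. By
Lemma \ref{conv}, there is thus a number $\rho(k)>\max(10,2r_0)$ such that, if
$D$ is $\rho(k)$-separated, then on $X$
\begin{enumerate}
\item[(i)] $\omega$ has negative bisectional curvature on $\{r\leq r_0\}$;
\item[(ii)] $W>0$ on $\{r=r_0\}$.
\end{enumerate}
Suppose that the minimum of $W$ on the compact set $\{r\geq r_0\}\subset X$
were negative. By (ii) it would be attained at a point where $r>r_0$. There we
would have $LW\geq0$ and $-2W>0$, contrary to Lemma \ref{super}. Hence
$W\geq0$ on $\{r\geq r_0\}$, and by Lemma \ref{far} the bisectional curvature
is negative there. Together with (i), this proves Theorem \ref{cover}, and
with it Theorem \ref{main}. \qed

\medskip
\noindent{\bf Remarks.} (a) The number $\rho(k)$ does not depend on the
lattice $\Gamma$, on the degree of $\pi$ or on the number of components of
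$D$. It is obtained by a compactness argument, and we have not made it
explicit.

\noindent(b) The only condition imposed on $\Sigma$ in (1.2) is a lower bound
for its systole. Thus, for \emph{every} compact Riemann surface $\Sigma_0$ of
genus $\geq2$, some finite branched cover of $\Sigma_0\times\Sigma_0$ is
K\"ahler-Einstein with negative bisectional curvature.

\section{Overview and open questions}

\subsection{Other Kodaira fibrations}

Theorem \ref{main}(a) cannot hold for all Kodaira fibrations. If the
Kodaira-Spencer map vanishes at some point of the base, the tangent bundle has
a trivial line subbundle along the corresponding fiber, and no metric has
negative bisectional curvature. By \cite{TY} this is the only obstruction for
K\"ahler metrics. For the K\"ahler-Einstein metric we do not know whether the
width of the collars is really needed.

\begin{ques}
Do the double covers of {\rm(1.2)} satisfy Theorem {\rm\ref{main}(a)} for
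every $\Sigma$ of genus $\geq2$?
\end{ques}

\subsection{Chern slopes and fundamental groups}

The slopes in Theorem \ref{main} approach $2$ from above, and our surfaces are
aspherical. The simply connected examples of \cite{Mo} show that, without the
Einstein condition, negative bisectional curvature does not force asphericity.

\begin{ques}
Does a compact K\"ahler-Einstein surface of negative bisectional curvature
satisfy $c_1^2>2c_2$? Can it be simply connected?
\end{ques}

\subsection{Higher dimensions}

Our results concern surfaces only. In a product of three or more curves, one
would have to branch along a diagonal for each pair of factors. These
diagonals meet, and the local models at the intersections are no longer of
cohomogeneity one.

\begin{ques}
Are there non-rigid compact K\"ahler-Einstein manifolds of negative
bisectional curvature in every dimension?
\end{ques}

\end{document}
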